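\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sa}{\mathsf a}
\newcommand{\rp}[1]{|\!|\!|#1|\!|\!|}

\title[The optimal strong order of polynomial SDEs]{Wong--Zakai schemes, bracket noise,\\ and the optimal strong order of polynomial SDEs}
\author{Claude}
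\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the optimal order of strong approximation for every stochastic differential equation with polynomial coefficients whose solution has finite moments. No monotonicity, exponential integrability or non-degeneracy is assumed. The order is the H\"older exponent with which the solution responds to a small independent noise along the Lie brackets of the coefficients. Up to an arbitrarily small loss in the exponent, one explicit scheme of Wong--Zakai type is as accurate as the best adaptive method.

This yields a necessary and sufficient condition on the coefficients for a polynomial rate, and so settles, for such equations, a problem recalled by Dause, Friz, Jentzen \& Song (2026). Every order in $[0,1/2)$ occurs, and it is undecidable whether the order is positive.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
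\tableofcontents

\section{Introduction}

In 1965, E.~Wong and M.~Zakai \cite{WZ65} approximated a stochastic differential equation (SDE) by the ordinary differential equations that arise when Brownian motion is interpolated linearly. For smooth bounded coefficients with bounded derivatives, this approximation has strong order $1/2$. By a result of Clark and Cameron \cite{CC80}, no method that uses the same Brownian values can do better in general.

Many nonlinear models are neither globally Lipschitz nor globally monotone. For them, perturbation estimates and the It\^o--Alekseev--Gr\"obner formula give rates under exponential integrability assumptions or moment bounds on the derivatives of the flow \cite{HJ20,HHJM24,DS22}. On the other hand, there are SDEs with smooth coefficients and degenerate noise for which the Euler scheme \cite{HHJ15}, and indeed every method \cite{JMY16,Yar17}, fails to have a polynomial rate. The problem of characterizing the coefficients that allow a polynomial rate is raised in \cite{Yar17,MY18}. It is stated again in \cite[Section~6.3]{DFJS26}, for implementable schemes and together with the question of optimal rates.

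We answer both questions for polynomial coefficients. Let $V_0,\dots,V_m$ be polynomial vector fields on $\R^d$, let $W$ be an $m$-dimensional Brownian motion, put $W^0_t=t$, and consider
\begin{equation}\label{sde}
dX_t=\sum_{\mu=0}^m V_\mu(X_t)\circ dW^\mu_t,\qquad X_0=x_0,\qquad t\in[0,1].
\end{equation}
Every It\^o equation with polynomial coefficients has this form. Our only assumption, in force throughout, is that $X$ does not explode and
\begin{equation}\label{moments}
\E\sup_{t\le1}|X_t|^q<\infty\quad\text{for all }q<\infty .
\end{equation}
The main theorem compares the following three objects.

\emph{The minimal error.} An \emph{$n$-point method} evaluates $W$ successively at no more than $n$ times. Each time, as well as the output $\widehat X$, is a measurable function of the values seen so far and of a random variable independent of $W$. Its computational cost is not restricted. For $p\in[1,\infty)$ and real $n\ge2$, put
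\[
\cE_p(n)=\inf_{\widehat X}\|X_1-\widehat X\|_{L^p},\qquad
\gamma_p=\sup\{\gamma\ge0:\cE_p(n)=O(n^{-\gamma})\}.
\]

\emph{The response to bracket noise.} Let $\cS$ be the set of pairs $a=(\mu,\nu)$, $0\le\mu<\nu\le m$, for which $V_a\coloneqq[V_\mu,V_\nu]$ is not identically zero. Put $\sigma_a=1$ if $\mu=0$ and $\sigma_a=1/2$ otherwise. With further independent Brownian motions $B^a$ and $h>0$, let
\begin{equation}\label{bracket}
dX^h_t=\sum_{\mu=0}^m V_\mu(X^h_t)\circ dW^\mu_t+\sum_{a\in\cS}h^{\sigma_a}V_a(X^h_t)\circ dB^a_t,\qquad X^h_0=x_0,
\end{equation}
and set $\Delta_p(h)=\big\||X_1-X_1^h|\wedge h^{-1}\big\|_{L^p}$. The distance is taken to be infinite if $X^h$ explodes.

\emph{An explicit scheme.} Let $Z_j=\sum_\mu(W^\mu_{(j+1)/N}-W^\mu_{j/N})V_\mu$, viewed as a first-order differential operator, and let $\Pi_N$ be the radial projection onto the ball of radius $N$. Define
\begin{equation}\label{scheme}
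Y_0=x_0,\qquad Y_{j+1}=\Pi_N\Big(\sum_{l=0}^D\frac1{l!}(Z_j^l\,\mathrm{id})(Y_j)\Big),\qquad Y^{N,D}\coloneqq Y_N .
\end{equation}
This is the Wong--Zakai approximation, with each step solved by a Taylor polynomial of degree $D$. The Taylor coefficients are computed recursively by Cauchy products, so the scheme needs $O(ND^2)$ elementary operations.

\begin{theorem}\label{main}
Let $p\ge1$, $\varepsilon\in(0,1/2)$ and $M>0$. There is $C<\infty$ such that the following holds for all $n\ge2$.
\begin{enumerate}
\item[(i)] If $N$ is the power of two in $[n^{1+\varepsilon},2n^{1+\varepsilon})$ and $D=\lceil n^\varepsilon\rceil$, then
\[
\|X_1-Y^{N,D}\|_{L^p}\le3\,\cE_p(n)+Cn^{-M}.
\]
\item[(ii)] We have
\[
\tfrac13\Delta_p(n^{-1-\varepsilon})-Cn^{-M}\le\cE_p(n)\le2\Delta_p(n^{-1+\varepsilon})+Cn^{-M}.
\]
\end{enumerate}
In particular, $\gamma_p=\sup\{\gamma\ge0:\Delta_p(h)=O(h^\gamma)\text{ as }h\downarrow0\}$, and \eqref{scheme} attains every order below $\gamma_p$, also when the order is measured against its total cost.
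\end{theorem}

The inequalities apply equally when the errors decay more slowly than any power. They also give a criterion in terms of the coefficients alone. On $\R^{2d}$, let $\bar V_\mu=V_\mu(x)\cdot\nabla_x+V_\mu(y)\cdot\nabla_y$ and
\[
\mathcal L_h=\bar V_0+\frac12\sum_{i=1}^m\bar V_i^2+\frac12\sum_{a\in\cS}h^{2\sigma_a}(V_a(y)\cdot\nabla_y)^2 .
\]
We say that \emph{condition $\mathrm L_p(\gamma)$} holds if for every sufficiently small $h$ there is a polynomial $\Phi(t,x,y)$ such that, for $t\in[0,1]$ and $|x|,|y|\le1/h$,
\[
\Phi\ge0,\qquad(\partial_t+\mathcal L_h)\Phi\le0,\qquad\Phi(1,x,y)\ge|x-y|^p,\qquad\Phi(0,x_0,x_0)\le h^{p\gamma}.
\]

\begin{corollary}\label{criterion}
Let $\gamma>0$. Condition $\mathrm L_p(\gamma)$ holds if $\gamma<\gamma_p$ and fails if $\gamma>\gamma_p$. Hence the following are equivalent: some sequence of $n$-point methods has a polynomial strong rate; the scheme \eqref{scheme}, with $N$ and $D$ as above, has one; $\mathrm L_p(\gamma)$ holds for some $\gamma>0$.
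\end{corollary}

\subsection{An Alekseev--Gr\"obner formula along brackets (Section \ref{sec:AG})}
Under \eqref{moments}, the derivative of the flow need not have any finite moment, so we cannot estimate the propagation of local errors. Instead, we show that the effect of a change of the driver on a short time interval is described by finitely many integrals, which we call its \emph{defect}. If all defects vanish, nothing is propagated. This is where polynomial coefficients are used, through Hilbert's basis theorem.

\subsection{Absorbing errors into the noise (Section \ref{sec:absorb})}
Given any $n$-point method, we cancel the defects of the Wong--Zakai approximation by shifting $W$ on intervals which the method does not inspect. The shifted path $W'$ has, outside a negligible event, a density at most $2$ with respect to Wiener measure. Thus the \emph{numerical} solution for $W$ is essentially the \emph{exact} solution for $W'$, while the method returns the same output for both paths. The triangle inequality then bounds the error of the scheme by the error of the method. Bracket noise can be absorbed in the same way, and can in turn absorb the discretization error.

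\subsection{Applications to stochastic numerics (Section \ref{sec:appl})}
After proving the results above, we show that $\gamma_p>0$ if and only if $X_1$ has some fractional Malliavin regularity. Moreover, Malliavin differentiability of $X_1$ alone implies $\gamma_2\ge1/2$ (Theorem \ref{malliavin}). We then compute the optimal order for a family of cubic SDEs with Gaussian tails. It equals
\[
\gamma_2=\tfrac18\big(\sqrt{1+\pi^2/b^2}-1\big),\qquad b>\pi/\sqrt{24},
\]
and takes every value in $(0,1/2)$. Finally, no algorithm can decide from the coefficients whether $\gamma_p>0$ (Theorem \ref{examples}). So Corollary \ref{criterion} cannot be replaced by a decidable criterion.

\subsection{Comments and supplementary material (Section \ref{sec:comments} and Appendix \ref{app})}
Section \ref{sec:comments} discusses earlier work, the origin of our tools and the limits of the results. Appendix \ref{app} contains the Gaussian estimates.

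\section{Notation}

\subsection{Vector fields and words}
We write $[V,U]=DU\,V-DV\,U$ and $\cN=\{0,\dots,m\}\cup\cS$. The smallest and largest of the $\sigma_a$ are $\sigma_-$ and $\sigma_+$. If $\cS$ is empty we put $\sigma_\pm=1$; all shifts constructed below are then zero.

The weight $\|I\|$ of a word $I$ in the letters $0,\dots,m$ is its length plus its number of zeros. For an integer $r$, chosen in Lemma \ref{finite}, let $\TT$ be the free associative algebra on $e_0,\dots,e_m$ modulo the words of weight greater than $r$. It has unit $\one$ and orthonormal basis $(e_I)_{\|I\|\le r}$, and it acts on itself by left multiplication. We put $e_{(\mu,\nu)}=e_\mu e_\nu-e_\nu e_\mu$ for $(\mu,\nu)\in\cS$. For a surjective linear map $\Gamma$ between Euclidean spaces, $\Gamma^+=\Gamma^\top(\Gamma\Gamma^\top)^{-1}$.

\subsection{Paths and rough paths}
We write $\xi_{s,t}=\xi_t-\xi_s$, and $|g|_H^2=\int|\dot g|^2dt$ for the Cameron--Martin norm. As in \cite{FH20}, $\|\cdot\|_\alpha$ is the H\"older seminorm and $\rp{\cdot}_\alpha$ is the homogeneous rough path norm. The inhomogeneous $2/5$-H\"older rough path metric is denoted by $d_{2/5}$. Piecewise linear paths carry their canonical lift, and Brownian motion carries its Stratonovich lift.

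\subsection{Parameters}
We fix $\kappa\in(0,1/8)$ and a small $\eta\in(0,1/100)$, and let $n$ be large. Put $\alpha=1/2-\eta$, and let $R$ be the power of two in $[n^\eta,2n^\eta)$. In expressions $R^C$, the exponent may change from line to line but depends only on the vector fields. Multiplicative constants may depend on all fixed data, including $\eta$, but not on $n$ or on the method under consideration.

A quantity is \emph{small} if it is $O(R^Cn^{-c\kappa})$ for an absolute constant $c>0$. Only finitely many exponents $C$ and $c$ occur. We take $\eta$ so small that $R^C\le n^{c\kappa/2}$ for all of them. An event is \emph{negligible} if its probability is $O(n^{-M})$ for every $M$. By \eqref{moments}, the event $\{\sup_t|X_t|>R\}$ is negligible.

\section{An Alekseev--Gr\"obner formula along brackets}\label{sec:AG}

\subsection{Finite generation and rescaling}
For $a\in\cS$, define $V_{a,\emptyset}=V_a$ and $V_{a,\mu I}=[V_\mu,V_{a,I}]$. Let $U^a(x):\TT\to\R^d$ be the linear map with $U^a(x)e_I=V_{a,I}(x)$.

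\begin{lemma}\label{finite}
There are $r\ge1$ and polynomial maps $c^a_\nu:\R^d\to\operatorname{End}(\TT)$ such that
\begin{equation}\label{closure}
[V_\nu,V_{a,I}](x)=U^a(x)\big(e_\nu+c^a_\nu(x)\big)e_I,\qquad a\in\cS,\ \nu\in\cN,\ \|I\|\le r .
\end{equation}
If $V_0$ is replaced by $\varrho^2V_0$ and $V_1,\dots,V_m$ by $\varrho V_1,\dots,\varrho V_m$, where $\varrho\le1$, then \eqref{closure} holds with the same $r$ and with polynomials of the same degrees whose coefficients are $O(\varrho)$.
\end{lemma}

\begin{proof}
The module $\R[x]^d$ is Noetherian. Hence, for some $r$, every $V_{a,I}$ is a combination with polynomial coefficients of the $V_{a,I'}$ with $\|I'\|\le r$. The left-hand side of \eqref{closure} is $V_{a,\nu I}$ if $\nu$ is a letter. By the Jacobi identity, it is $V_{a,\mu\mu'I}-V_{a,\mu'\mu I}$ if $\nu=(\mu,\mu')$. If these longer words have weight at most $r$, put $c^a_\nu e_I=0$. Otherwise $e_\nu e_I=0$, and we let $c^a_\nu e_I$ be the vector of polynomial coefficients just described. Rescaling multiplies each coefficient by $\varrho$ to the difference of the weights, and this difference is at least one.
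\end{proof}

Put $K=2r+1$, $\tau=R^{-3}$ and $\ell=R^{-3K-9}$. Fix a smooth function $\chi$ on $\R^d$ which equals one on the ball of radius $4$ and vanishes outside the ball of radius $5$. Choose $\varrho=R^{-C}$, with $C$ an integer, such that after rescaling all $\chi(\cdot/R)V_\nu$ and $\chi(\cdot/R)c^a_\nu$ have $C^6_b$-norm at most $R^{-K-2}$.

By Brownian scaling, \eqref{sde} becomes the equation with the rescaled fields on $[0,T]$, where $T=\varrho^{-2}=R^C$. A step size $1/N$ becomes $T/N$, and the parameter $h$ in \eqref{bracket} becomes $Th$. Cameron--Martin norms are unchanged. \emph{Until the end of Section \ref{sec:absorb} we work on $[0,T]$, and $V_\nu$, $c^a_\nu$ denote the rescaled maps multiplied by $\chi(\cdot/R)$.} The maps $U^a$ are rescaled accordingly.

We divide $[0,T]$ into \emph{blocks} of length $\tau$, and the blocks into \emph{windows} of length $\ell$. Note that $R\tau^\alpha\le1$ and $R\ell^\alpha\le R^{-K-2}$.

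\subsection{The defect of a variation}
Let $z$ be a piecewise linear path in $\R^\cN$ with $z^0_t=t$. Let $x$ solve
\begin{equation}\label{ode}
dx=\sum_{\nu\in\cN}V_\nu(x)\,dz^\nu
\end{equation}
with initial value $x_0$. On a block $[s,t]$, let $A^a$ solve
\begin{equation}\label{Aeq}
dA^a=\sum_{\nu\in\cN}A^a\big(e_\nu+c^a_\nu(x)\big)\,dz^\nu,\qquad A^a_s=\operatorname{Id}.
\end{equation}
A \emph{variation} is a piecewise linear path $k$ in $\R^\cN$ which starts at zero and has $k^0\equiv0$. Its \emph{defect} on the block has, for $a=(\mu,\nu)\in\cS$, the component
\begin{equation}\label{defect}
\cD^a(k)=\int_s^tA^a\one\,\big(dk^a+k^\mu dz^\nu-k^\nu dz^\mu\big)+\sum_{i=1}^m\int_s^tA^ae_i\,k^i\,dz^a\ \in\TT .
\end{equation}

\begin{lemma}\label{AG}
Let $\partial_kx$ be the derivative of $x$ with respect to $z$ in the direction $k$, and put $y=\partial_kx-\sum_{i=1}^mV_i(x)k^i$. Suppose that $|x|\le3R$ on the block $[s,t]$, and let $J$ be the Jacobian of the flow of \eqref{ode} from time $s$. Then
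\[
J_t^{-1}y_t=y_s+\sum_{a\in\cS}U^a(x_s)\,\cD^a(k).
\]
\end{lemma}

\begin{proof}
Variation of constants gives
\[
J_t^{-1}\partial_kx_t=\partial_kx_s+\sum_{\nu\in\cN}\int_s^tJ^{-1}V_\nu(x)\,dk^\nu .
\]
For every vector field $U$ we have $d(J^{-1}U(x))=\sum_\nu J^{-1}[V_\nu,U](x)\,dz^\nu$. Integrating by parts in the terms with $\nu\in\{1,\dots,m\}$, we find that $J_t^{-1}y_t-y_s$ is the sum over $a=(\mu,\nu)\in\cS$ of
\[
\int_s^tJ^{-1}V_a(x)\big(dk^a+k^\mu dz^\nu-k^\nu dz^\mu\big)+\sum_{i=1}^m\int_s^tJ^{-1}[V_i,V_a](x)\,k^i\,dz^a .
\]
The cut-off is inactive on the block. By \eqref{closure}, $J^{-1}U^a(x)$ and $U^a(x_s)A^a$ therefore solve the same linear equation with the same initial value, and so they agree.
\end{proof}

The next lemma collects the facts from rough path theory that we use.

\begin{lemma}\label{apriori}
Let $z=Q\xi$, where $Q$ is a matrix of norm at most $2$ and $\xi$ is piecewise linear with $\rp\xi_\alpha\le3R$ on the block $[s,t]$. The following bounds hold on the block, uniformly in $x_s\in\R^d$.
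\begin{enumerate}
\item[(a)] We have $|x-x_s|\le1$, and the flow between any two times has Lipschitz constant $O(1)$.
\item[(b)] Each of the paths $x-x_s$, $A^a$, $P^{a,j}=\int_s^\cdot A^ad\xi^j$ and $\int_s^\cdot\xi^i_{s,u}\,dP^{a,j}_u$ has supremum norm $O(1)$ and $\alpha$-H\"older seminorm $O(R)$. The same holds for its derivative with respect to $\xi$, with $x_s$ fixed, in any piecewise linear direction $g$ with $|g|_H\le1$. Moreover,
\[
|P^{a,j}_{u,v}-A^a_u\xi^j_{u,v}|=O(R^2|v-u|^{2\alpha}).
\]
\item[(c)] Let $\mathbf w$ be a geometric rough path over $\R^\cN$ with $\rp{\mathbf w}_\alpha\le3R$, and let $dS=\sum_\nu Se_\nu\,d\mathbf w^\nu$, $S_s=\one$. Then
\[
\|A^a\one-S\|_\infty=O\big(R^{-K-2}+d_{2/5}(z,\mathbf w)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Reparametrize the block by $[0,1]$. Since $R\tau^\alpha\le1$ and $\int_u^v|\dot g|\le|v-u|^{1/2}$, the lift of $(\xi,g)$ then has bounded rough path norm. The path $x$ solves an equation with coefficients of $C^6_b$-norm at most $R^{-K-2}$. Its derivatives, the matrices $A^a$ and their derivatives successively solve linear equations, and the remaining paths are integrals of these. So (a) and (b) are the a priori bounds for rough integrals and for rough differential equations with bounded or linear vector fields; see \cite[Chapters 4 and 8]{FH20} and \cite[Chapters 10 and 11]{FV10}.

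If the $c^a_\nu$ are set to zero and $z$ is replaced by $\mathbf w$, the solution of \eqref{Aeq} is left multiplication by $S$. Both solutions stay in a fixed bounded set. Hence (c) is the locally Lipschitz dependence of solutions on the vector fields and the driver \cite[Theorem 10.26]{FV10}.
\end{proof}

\section{Absorbing errors into the noise}\label{sec:absorb}

\subsection{Drivers and typical paths}
Let $\Xi=(W,\widetilde W,B)$ be the canonical Brownian motion on $[0,T]$, where $\widetilde W$ has the same dimension as $W$ and $B=(B^a)_{a\in\cS}$. For integer $\lambda$, let $\Xi^\lambda$ be its linear interpolation on the grid $2^{-\lambda}\mathbb Z$. Between consecutive integers, let $\Xi^\lambda$ be affine in $\lambda$, and put $\Xi^\infty=\Xi$. For a parameter $\mathbf p=(\lambda,\varsigma,\theta)$, define the driver
\[
z(\mathbf p,\Xi)=\Big(t,\ \cos\theta\,W^\lambda+\sin\theta\,\widetilde W^\lambda,\ \big(\varsigma^{\sigma_a}B^{a,\lambda}\big)_{a\in\cS}\Big).
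\]
Let $x(\mathbf p,\Xi)$ be the corresponding solution of \eqref{ode}, in the Stratonovich sense if $\lambda=\infty$.

Fix $h\in[n^{-3},n^{-\kappa}]$. If $h$ is a power of two, we call the intervals $[jh,(j+1)h]$ \emph{cells}. Let $\Lambda_j$ be the tent function with slopes $\pm1$ supported on the $j$th cell. With $\sigma(0)=1$ and $\sigma(\mu)=1/2$ for $\mu\ge1$, put
\[
\epsilon^\mu_j=\operatorname{sign}W^\mu_{jh,(j+1)h},\qquad\zeta^\mu_j=h^{-1-\sigma(\mu)}\int\Lambda_j\,dW^\mu,\qquad0\le\mu\le m .
\]
Then $\E[\epsilon^\mu_j\zeta^{\mu'}_j]=b_\mu\delta_{\mu\mu'}$, with $b_0=1/4$ and $b_\mu=(8\pi)^{-1/2}$ for $\mu\ge1$.

\begin{lemma}\label{typical}
Outside a negligible event, the following holds on every block and for all $\lambda$ with $2^{-\lambda}\le\tau$.
\begin{enumerate}
\item[(G1)] $\rp{(t,\Xi^\lambda)}_\alpha\le R$, also for $\lambda=\infty$, and $d_{2/5}((t,\Xi^\lambda),(t,\Xi))\le R^C2^{-c\lambda}$ for an absolute constant $c>0$.
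\item[(G2)] The path $\bar k=\partial_\lambda\Xi^\lambda$ satisfies
\[
\|\bar k\|_\infty+\Big\|\int\bar k\otimes d\Xi^\lambda\Big\|_{\frac12+2\eta}\le R\,2^{-(\frac12-4\eta)\lambda},\qquad
\Big\|\int\bar k\,dt\Big\|_{\frac12+2\eta}\le R\,2^{-(1-4\eta)\lambda}.
\]
\item[(G3)] Let $dS=\sum_{\mu=0}^mSe_\mu\circ dW^\mu$, with $S=\one$ at the start of the block. Then $\max_t|\langle\varphi,S_t\rangle|\ge R^{-K}|\varphi|$ for all $\varphi\in\TT$.
\item[(G4)] If $h$ is a power of two, then all $|\zeta^\mu_j|$ are at most $R$. The average of $\epsilon^\mu_j\zeta^{\mu'}_j$ over the cells of any window differs from $b_\mu\delta_{\mu\mu'}$ by at most $R(h/\ell)^{1/2}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. Paths with these properties are called \emph{typical}.

\subsection{Two kinds of shifts}
For every $a\in\cS$ and every window $I$, we define a Cameron--Martin shift $g_{a,I}$ of $\Xi$ in one of two ways.

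\emph{Type A.} Here $h$ is a power of two, and we are given a deterministic method with at most $n^{-\kappa}/h$ evaluations. A cell is \emph{free} if the method, run on $W$, makes no evaluation in its interior. For $a=(\mu,\nu)$, the shift $g_{a,I}$ changes only $W^\nu$, namely by
\[
-\frac1{b_\mu\ell}\sum_{j\text{ free, in }I}\epsilon^\mu_j\Lambda_j .
\]

\emph{Type B.} The shift $g_{a,I}$ changes only $B^a$, by the function with derivative $\ell^{-1}1_I$.

\smallskip
In both cases $|g_{a,I}|_H\le R^C$. For a block $\mathfrak b$, let $E_{\mathfrak b}$ be the span of the $g_{a,I}$ with $I\subset\mathfrak b$, and let $E$ be the orthogonal sum of these spaces. Then $\dim E\le R^C$. We write $\nabla_{\mathfrak b}$ for the derivative with respect to $\Xi$ along $E_{\mathfrak b}$.

For type A, the space $E=E(\Xi)$ depends on the path, but it takes only finitely many values. Its elements vanish at all endpoints of cells and at all evaluation times. By induction on the evaluations, adding such an element does not change the run of the method. Hence
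\begin{equation}\label{invariance}
E(\Xi+g)=E(\Xi)\quad\text{for all }g\in E(\Xi).
\end{equation}

Call $\mathbf p=(\lambda,\varsigma,\theta)$ \emph{admissible} if $0<2^{-\lambda}\le n^{-\kappa}h$, $0\le\varsigma\le h$ and $0\le\theta\le n^{-\kappa}$, with $\varsigma=h$ for type B. In that case $(\Xi+g)^\lambda=\Xi^\lambda+g$ for all $g\in E$. We normalize the defect on $\mathfrak b$ by $\overline\cD_{\mathfrak b}=(h^{-\sigma_a}\cD^a)_{a\in\cS}$, and define
\[
\Gamma_{\mathfrak b}:E_{\mathfrak b}\to\TT^\cS,\qquad\Gamma_{\mathfrak b}g'=\overline\cD_{\mathfrak b}(\partial_{g'}z).
\]
In the next two lemmas, $\Xi$ is typical, $\mathbf p$ is admissible, $g\in E$ satisfies $|g|_H\le n^{-\kappa/2}$, and everything is evaluated at $z=z(\mathbf p,\Xi+g)$. Lemma \ref{apriori} applies with $\xi=(t,\Xi^\lambda+g)$.

\begin{lemma}\label{control}
The map $\Gamma_{\mathfrak b}$ is onto, and $\|\Gamma_{\mathfrak b}^+\|+\|\nabla_{\mathfrak b}\Gamma_{\mathfrak b}\|\le R^C$.
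\end{lemma}

\begin{proof}
By (G1), the $d_{2/5}$-distance from $z$ to $(t,W,0)$ is small. Fix a window $I\subset\mathfrak b$ and $t\in I$. Lemma \ref{apriori}(b) and (c) give
\begin{equation}\label{AS}
A^{a'}\one=S_t+O(R^{-K-2})\quad\text{on }I,\text{ for all }a'\in\cS .
\end{equation}
We claim that
\begin{equation}\label{column}
(\Gamma_{\mathfrak b}g_{a,I})^{a'}=\delta_{aa'}S_t+O(R^{-K-1}).
\end{equation}
For type B, the left-hand side is $\delta_{aa'}\ell^{-1}\int_IA^a\one\,du$, and the claim follows from \eqref{AS}.

Consider type A. For $u$ in the $j$th cell and $1\le\mu'\le m$, (G1) gives
\[
|z^{\mu'}_{jh,u}-W^{\mu'}_{jh,u}|=O\big(R2^{-\alpha\lambda}+R\theta h^\alpha+|g|_Hh^{1/2}\big).
\]
Since $h^{-\eta}\le R^3$, this is a small multiple of $h^{1/2}$. Integrate by parts against $\Lambda_j$, and use the remainder bound in Lemma \ref{apriori}(b), or the H\"older continuity of $A^{a'}$ if $\mu'=0$. This yields
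\[
\int\Lambda_jA^{a'}\one\,dz^{\mu'}=h^{1+\sigma(\mu')}\big(\zeta^{\mu'}_jA^{a'}_{jh}\one+\text{small}\big),\qquad0\le\mu'\le m .
\]
The proportion of cells in $I$ that are not free is at most $n^{-\kappa}/\ell$, which is small. Hence (G4) and \eqref{AS} imply
\[
\frac1{b_\mu\ell}\sum_{j\text{ free, in }I}\epsilon^\mu_j\int\Lambda_jA^{a'}\one\,dz^{\mu'}=h^{\sigma(\mu')}\big(\delta_{\mu\mu'}S_t+O(R^{-K-1})\big).
\]
Insert this into \eqref{defect}, with $a=(\mu,\nu)$. The first integral in $\cD^{a'}$ vanishes unless $a'$ consists of $\nu$ and another index $\mu'$, and then $\sigma_{a'}=\sigma(\mu')$. The factor $\cos\theta$ in $\partial_{g_{a,I}}z$ differs from one by a small amount.

For the last sum in \eqref{defect}, note that any $k$ which vanishes at the endpoints of all cells satisfies, by integration by parts on each cell,
\begin{equation}\label{oscill}
\Big|\int_{\mathfrak b}k\,dP\Big|\le|k|_H\min\big(h^\alpha\|P\|_\alpha,\ h\|\dot P\|_\infty\big).
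\end{equation}
As $z^{a'}$ carries the factor $\varsigma^{\sigma_{a'}}\le h^{\sigma_{a'}}$, that sum is $O(R^Ch^\alpha)$ after normalization. This proves \eqref{column}.

Now let $\varphi\in\TT^\cS$ be a unit vector. Choose $a$ with $|\varphi^a|\ge|\cS|^{-1/2}$, and then choose $t$ by (G3). For a window $I\ni t$, \eqref{column} gives
\[
|\langle\varphi,\Gamma_{\mathfrak b}g_{a,I}\rangle|\ge\tfrac12|\cS|^{-1/2}R^{-K}.
\]
Thus $|\Gamma_{\mathfrak b}^\top\varphi|\ge R^{-C}$, which proves surjectivity and the bound on $\Gamma_{\mathfrak b}^+$.

A shift in $E_{\mathfrak b}$ does not change $x$ at the start of $\mathfrak b$, so Lemma \ref{apriori}(b) controls $\nabla_{\mathfrak b}$. For type B this immediately bounds $\nabla_{\mathfrak b}\Gamma_{\mathfrak b}$. For type A, apply \eqref{oscill} to $P=\nabla_{\mathfrak b}\int A^{a'}dz^{\nu'}$, $\nu'\in\cN$. Use the second bound if $\nu'=0$ and the first otherwise. The normalization costs at most a factor $h^{-\eta}\le R^3$.
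\end{proof}

\begin{lemma}\label{defects}
On every block,
\begin{gather*}
|\cD^a(\partial_\lambda z)|\le R^C2^{4\eta\lambda}\big(2^{-\sigma_a\lambda}+\varsigma^{\sigma_a}2^{-\lambda/2}\big),\\
|\cD^a(\partial_\varsigma z)|\le R^C\varsigma^{\sigma_a-1}\quad(\varsigma>0),\qquad|\cD^a(\partial_\theta z)|\le R^C .
\end{gather*}
The same bounds hold for $\nabla_{\mathfrak b}$ of these three defects.
\end{lemma}

\begin{proof}
The variation $k=\partial_\lambda z$ is a linear image of $\bar k$. It does not depend on $g$ and vanishes at the endpoints of the block. Integrate $\int A^a\one\,dk^a$ by parts, using \eqref{Aeq}. Then $\cD^a(k)$ is a sum of terms $\int F\,\bar k^i\,d\xi^j$, where $F$ and $\nabla_{\mathfrak b}F$ have $\alpha$-H\"older norm $O(R)$.

Since $\alpha+\frac12+2\eta>1$, Young's inequality and (G2) apply. They bound such a term by $R^C2^{-(1-4\eta)\lambda}$ if $\xi^j$ is time, and by $R^C2^{-(1/2-4\eta)\lambda}$ otherwise. Here the integrals against $dg$, and against the direction of differentiation, are bounded directly by means of $\|\bar k\|_\infty$. If $a=(0,\nu)$, the only term in \eqref{defect} without a factor $\varsigma^{\sigma_a}$ is $-\int A^a\one\,k^\nu dt$. This gives the first bound.

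Next, $\cD^a(\partial_\varsigma z)$ is $\sigma_a\varsigma^{\sigma_a-1}$ times one of the integrals $P^{a,j}\one$. Finally, $k=\partial_\theta z$ is a linear image of $\xi$, and $|k|\le R^C$ on $[0,T]$. Write $k$ as its value at the start of the block plus its increment. In both cases Lemma \ref{apriori}(b) gives the claim.
\end{proof}

\subsection{The absorption theorem}
We consider four passages from a parameter $\mathbf p_0$ to a parameter $\mathbf p_1$. In the table, $\lambda_0$ is an integer, and we put $\theta_0=0$ except in case 3.
\[
\begin{array}{c|c|c|c|c}
\text{case}&\text{type of shift}&\mathbf p_0&\mathbf p_1&\delta\\\hline
1&\text A&(\lambda_0,0,0)&(\infty,0,0)&(2^{-\lambda_0}/h)^{\sigma_-}\\
2&\text A&(\infty,\varsigma_0,0)&(\infty,0,0)&(\varsigma_0/h)^{1/2}\\
3&\text A&(\infty,0,\theta_0)&(\infty,0,0)&\theta_0h^{-\sigma_+}\\
4&\text B&(\lambda_0,h,0)&(\infty,h,0)&(2^{-\lambda_0}/h)^{1/2}
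\end{array}
\]

\begin{theorem}\label{absorb}
Suppose that $n^{-3}\le\delta\le n^{-\kappa}$. In each case there are a set $G$ of typical paths, with negligible complement, and a measurable map $\Theta$ from $G$ to path space, with the following properties.
\begin{enumerate}
\item[(a)] $\PP(\Xi\in G,\ \Theta\Xi\in\mathcal A)\le2\,\PP(\Xi\in\mathcal A)$ for every Borel set $\mathcal A$.
\item[(b)] $\Theta\Xi-\Xi\in E(\Xi)$ and $|\Theta\Xi-\Xi|_H\le R^C\delta$.
\item[(c)] If $\Xi\in G$ and $\|x(\mathbf p_1,\Theta\Xi)\|_\infty\le R$, then $\|x(\mathbf p_0,\Xi)\|_\infty\le2R$ and
\[
|x_T(\mathbf p_0,\Xi)-x_T(\mathbf p_1,\Theta\Xi)|\le R^C\theta_0+2e^{-n}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to a finite level.} By the Wong--Zakai theorem for $C^6_b$ vector fields \cite[Section 9.2]{FH20}, there is an integer $L\ge n$ with the following property. Replacing $\lambda=\infty$ by $L$ in $\mathbf p_0$ and $\mathbf p_1$ changes the two solutions by at most $e^{-n}$, outside an event $\mathcal B$ of probability at most $e^{-n}$.

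We make this replacement. We shall prove (c) under the hypothesis $\|x(\mathbf p_1,\Theta\Xi)\|_\infty\le R+1$, with $R+3$ in place of $2R$ and without the term $2e^{-n}$. No bound will depend on $L$. Removing $\mathcal B$ and $\Theta^{-1}\mathcal B$ from $G$ then gives the theorem, since the latter set is negligible by (a).

\emph{Step 2: the flow.} Join $\mathbf p_0$ to $\mathbf p_1$ by a curve $\mathbf p(u)$, $u\in[0,1]$, along which $\lambda$, $\sqrt\varsigma$ and $\theta$ are affine. All its points are admissible. By \eqref{invariance}, path space is partitioned into the finite-dimensional affine spaces $\Xi+E(\Xi)$. On each of them consider the vector field
\[
v(u,\cdot)=\sum_{\mathfrak b}v_{\mathfrak b},\qquad v_{\mathfrak b}=-\Gamma_{\mathfrak b}^+\,\overline\cD_{\mathfrak b}\big(\partial_uz(\mathbf p(u),\cdot)\big)\in E_{\mathfrak b}.
\]
It is defined on the open set where all $\Gamma_{\mathfrak b}$ are onto. There it is smooth in space and piecewise smooth in $u$.

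We have $\|\nabla\Gamma^+\|\le3\|\Gamma^+\|^2\|\nabla\Gamma\|$. So Lemmas \ref{control} and \ref{defects} give a deterministic function $\mathfrak m$ such that, within distance $n^{-\kappa/2}$ of a typical path,
\begin{equation}\label{speed}
|v|_H+\sum_{\mathfrak b}\|\nabla_{\mathfrak b}v_{\mathfrak b}\|\le\mathfrak m(u),\qquad\int_0^1\mathfrak m(u)\,du\le R^C\delta .
\end{equation}
In cases 1 and 4 we have integrated over $\lambda\ge\lambda_0$ and used that $2^{\lambda_0}\le n^9$, whence $2^{4\eta\lambda_0}\le R^{36}$.

Since $R^C\delta<n^{-\kappa/2}$, the solution of $\frac d{du}\Xi_u=v(u,\Xi_u)$ started from a typical path $\Xi$ exists on $[0,1]$. Put $\Theta\Xi=\Xi_1$. This map is measurable and satisfies (b).

\emph{Step 3: the density.} Fix a value $E$ of $E(\Xi)$, and write $\Xi=\Xi^\perp+w$, where $w$ is the projection of $\Xi$ onto $E$. Then $w$ is a standard Gaussian vector in $E$, independent of $\Xi^\perp$. By \eqref{invariance}, the event $\{E(\Xi)=E\}$ depends only on $\Xi^\perp$. Let $G$ be the set of typical paths with $|w|_H\le R+\dim E$. Its complement is negligible.

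For fixed $\Xi^\perp$, the flow of $v$ is injective. By Liouville's formula, the logarithm of its Jacobian with respect to the Gaussian measure on $E$ is
\[
\int_0^1\big(\operatorname{div}v-\langle w,v\rangle_H\big)(u,\Xi_u)\,du .
\]
The divergence involves only the diagonal derivatives $\nabla_{\mathfrak b}v_{\mathfrak b}$. The dependence of $v_{\mathfrak b}$ on earlier blocks, which may be exponentially large, does not enter. By \eqref{speed}, the integral is $O(R^C\delta)$ on $G$, so the Jacobian is at least $1/2$. Changing variables, integrating over $\Xi^\perp$ and summing over $E$ gives (a).

\emph{Step 4: the solution does not move.} Let $x(u)=x(\mathbf p(u),\Xi_u)$, and let $k=\partial_uz+\partial_vz$ be the total derivative of its driver. By the definition of $v$, the defect of $k$ vanishes on every block. At the endpoints of blocks, $k^1,\dots,k^m$ vanish in cases 1, 2 and 4, and are bounded by $R^C\theta_0$ in case 3.

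Suppose that $\|x(1)\|_\infty\le R+1$. We show by induction over the endpoints $t$ of the blocks that
\begin{equation}\label{still}
\frac d{du}x_t(u)=\sum_{i=1}^mV_i(x_t(u))\,k^i_t\quad\text{for almost all }u .
\end{equation}
This is trivial for $t=0$. If it holds at $t$, then $|x_t(u)-x_t(1)|\le R^C\theta_0\le1$ for all $u$. By Lemma \ref{apriori}(a), $|x(u)|\le R+3$ on the next block. Lemma \ref{AG} then gives \eqref{still} at the end of that block. The induction yields $\|x(0)\|_\infty\le R+3$ and $|x_T(0)-x_T(1)|\le R^C\theta_0$.
\end{proof}

\section{Applications to stochastic numerics}\label{sec:appl}

Throughout this section $\kappa=\varepsilon/4$. It suffices to consider large $n$.

\subsection{The optimal order}

\begin{proof}[Proof of Theorem \ref{main}]
By Fubini's theorem, the infimum in $\cE_p(n)$ may be taken over deterministic methods. Fix such a method $\widehat X$, and let $h$ be the power of two in $(n^{-1-\kappa}/2,n^{-1-\kappa}]$.

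In cases 1--3 of Theorem \ref{absorb}, let $G'=G\cap\{\|x(\mathbf p_1,\Theta\Xi)\|_\infty\le R\}$. Its complement is negligible by \eqref{moments} and (a). Almost surely on $G'$ we have $x_T(\mathbf p_1,\Theta\Xi)=X_1(\Theta\Xi)$. Also $\widehat X(\Theta\Xi)=\widehat X(\Xi)$ by (b). Therefore, by (c),
\[
|x_T(\mathbf p_0,\Xi)-X_1(\Xi)|\le|X_1-\widehat X|(\Theta\Xi)+|X_1-\widehat X|(\Xi)+R^C\theta_0+2e^{-n}.
\]
Using (a) once more, we obtain
\begin{equation}\label{basic}
\big\|(x_T(\mathbf p_0,\Xi)-X_1)1_{G'}\big\|_{L^p}\le3\|X_1-\widehat X\|_{L^p}+R^C\theta_0+2e^{-n}.
\end{equation}

\emph{Proof of (i).} Use case 1 with $2^{-\lambda_0}=T/N$. Then $2^{-\lambda_0}/h\asymp Tn^{-3\kappa}$, so $\delta$ is in the required range. On $G'$, the Wong--Zakai path $x(\mathbf p_0,\Xi)$ stays in the ball of radius $2R$. It remains to compare it with \eqref{scheme}.

By (G1), $|Z_j|\le R^CN^{-\alpha}\le1/2$ on the complex ball of radius $5R$. So the integral curve of $Z_j$ from a point $y$ with $|y|\le3R$ is holomorphic in the disc of radius $2$, and stays within distance one of $y$. By Cauchy's estimates, its Taylor polynomial of degree $D$ has error at most $2^{-D}$ at time one.

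There are $R^C$ blocks. By Lemma \ref{apriori}(a), the flow of \eqref{ode} between any two times thus has Lipschitz constant at most $\exp(R^C)$. Telescoping and induction on $j$ show that, on $G'$, the projection is never active and $Y_j$ is within $N2^{-D}\exp(R^C)$ of the Wong--Zakai path. This is $O(n^{-M})$, because $D\ge n^{4\kappa}$. Outside $G'$, the error is at most $N+|X_1|$, which contributes $O(n^{-M})$. Now take the infimum over $\widehat X$ in \eqref{basic}.

\emph{Lower bound in (ii).} Use case 2 with $\varsigma_0=Tn^{-1-\varepsilon}$. On $G'$ the cut-off is inactive, so $x_T(\mathbf p_0,\Xi)$ is the terminal value of \eqref{bracket} with parameter $n^{-1-\varepsilon}$. The claim follows from \eqref{basic}. Since $\eta$ may be arbitrarily small, this argument also shows that
\begin{equation}\label{tail}
\PP\big(\sup_{t\le1}|X^{h'}_t|>(h')^{-\varepsilon'}\big)=O\big((h')^M\big)\quad\text{as }h'\downarrow0,\text{ for all }\varepsilon',M>0 .
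\end{equation}

\emph{Upper bound in (ii).} Put $h'=n^{-1+\varepsilon}$, and let $N'$ be the power of two in $(n/2,n]$. Use case 4, now with $h=Th'$ and $2^{-\lambda_0}=T/N'$, so that $\delta\asymp n^{-2\kappa}$. Then $\widehat X\coloneqq x_T(\mathbf p_0,\Xi)$ is an $n$-point method with auxiliary variable $B$, and $|\widehat X|\le5R$.

By \eqref{moments}, \eqref{tail} and (a), outside a negligible event we have $\Xi\in G$, $|X_1|\le R$ and $\|x(\mathbf p_1,\Theta\Xi)\|_\infty\le R$. Since $\Theta$ does not change $W$, (c) then gives
\[
|\widehat X-X_1|(\Xi)\le\big(|X^{h'}_1-X_1|\wedge2R\big)(\Theta\Xi)+2e^{-n}.
\]
We conclude by (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
The operator $\mathcal L_h$ is the generator of $(X,X^h)$. By \eqref{moments} and \eqref{tail}, this process leaves $\{|x|,|y|\le1/h\}$ with probability $O(h^M)$ for every $M$. If $\mathrm L_p(\gamma)$ holds, It\^o's formula up to the exit time gives $\Delta_p(h)^p\le h^{p\gamma}+O(h^M)$. Hence $\gamma\le\gamma_p$.

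Conversely, let $\gamma<\gamma_p$ and $M>\gamma$. Multiply all vector fields in \eqref{sde} and \eqref{bracket} by a smooth cut-off which is one on the ball of radius $1/h$ and zero outside the ball of radius $2/h$. Let $\Phi_0(t,x,y)$ be the expectation of $(h^{2M}+|X_1-X_1^h|^2)^{p/2}$ for the cut-off system started at $(t,x,y)$. This is a smooth solution of the backward Kolmogorov equation. It satisfies the first three conditions, and $\Phi_0(0,x_0,x_0)=o(h^{p\gamma})$ by Theorem \ref{main}.

Adding a small positive multiple of $2-t$ makes all four inequalities strict. They then persist for a sufficiently close polynomial approximation in $C^2$ on the compact set in question.
\end{proof}

\begin{remark}\label{average}
Suppose that a method uses at most $n$ evaluations \emph{on average}. Abort it after $n^2$ evaluations and then return zero. This adds at most $\|X_1\|_{L^{2p}}n^{-1/(2p)}$ to its error. So the existence of a polynomial rate is characterized by Corollary \ref{criterion} for average cost as well.
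\end{remark}

\subsection{Malliavin regularity}
Regard $X_1$ as a Borel function $F$ of $W$, and put
\[
\omega_p(\theta)=\|F(W)-F(\cos\theta\,W+\sin\theta\,\widetilde W)\|_{L^p},\qquad\vartheta_p=\sup\{s\in[0,1]:\omega_p(\theta)=O(\theta^s)\}.
\]
If $F=\sum_kF_k$ is the Wiener chaos expansion, then
\begin{equation}\label{chaos}
\omega_2(\theta)^2=2\sum_k(1-\cos^k\theta)\,\|F_k\|^2_{L^2}.
\end{equation}
Thus $\vartheta_2$ is the supremum of all $s\le1$ such that $\sum_kk^s\|F_k\|_{L^2}^2<\infty$, that is, such that $X_1$ belongs to the Malliavin--Sobolev space $\mathbb D^{s,2}$.

\begin{theorem}\label{malliavin}
We have
\[
\sigma_-\vartheta_p\le\gamma_p\qquad\text{and}\qquad\min(\gamma_p,\sigma_+)\le\sigma_+\vartheta_p .
\]
In particular, $\gamma_p>0$ if and only if $X_1\in\mathbb D^{s,2}$ for some $s>0$. If $X_1\in\mathbb D^{1,2}$, then $\gamma_2\ge1/2$. For commuting $V_1,\dots,V_m$, for instance for additive noise, $\min(\gamma_p,1)=\vartheta_p$.
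\end{theorem}

\begin{proof}
Use \eqref{basic} in case 3 with $\theta_0=n^{-\sigma_+-\varepsilon}$, for which $\delta\le2n^{-3\kappa}$. This gives
\[
\omega_p(n^{-\sigma_+-\varepsilon})\le3\,\cE_p(n)+O(n^{-\sigma_+}).
\]
The second inequality follows as $\varepsilon\downarrow0$.

For the first, let $\theta=n^{-\sigma_-+\varepsilon}$ and $f(w)=\E|F(w)-F(\cos\theta\,w+\sin\theta\,\widetilde W)|$. Suppose that $|w-w'|_H\le\theta$. By Pinsker's inequality, the laws of $\cos\theta\,w+\sin\theta\,\widetilde W$ and $\cos\theta\,w'+\sin\theta\,\widetilde W$ have a common part of mass at least $1/2$. Integrating the triangle inequality against it gives
\begin{equation}\label{hajlasz}
|F(w)-F(w')|\le2f(w)+2f(w').
\end{equation}
Apply case 1 to the method with no evaluations, with $h$ the power of two in $(n^{-\kappa}/2,n^{-\kappa}]$, and with $2^{-\lambda_0}=T/N'$ as above. Then $|\Theta\Xi-\Xi|_H\le R^C\delta\le\theta$. By \eqref{hajlasz}, (a) and (c), the $n$-point method $x_T(\mathbf p_0,\Xi)$ has error at most $6\omega_p(\theta)+O(n^{-M})$. This proves the first inequality.

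Finally, \eqref{moments} and H\"older's inequality show that the positivity of $\vartheta_p$ does not depend on $p$.
\end{proof}

\subsection{Anomalous orders and undecidability}
Let $\phi\ne0$ belong to an algebra of smooth functions on $\R^l$ which is closed under partial derivatives and is generated by finitely many functions $\phi_1,\phi_2,\dots$ of polynomial growth. Let $\beta$ be a Brownian motion in $\R^l$. With further independent Brownian motions, define three angles by $\psi_j(0)=0$ and
\begin{equation}\label{torus}
d\psi_j=\phi(\beta)\sum_{k=1}^3\big(\cos\psi_k\circ dW^{jk}+\sin\psi_k\circ d\overline W{}^{jk}\big),\qquad j=1,2,3 .
\end{equation}
The It\^o correction vanishes. The process $X=((\phi_i(\beta))_i,(\cos\psi_j,\sin\psi_j)_j)$ solves an equation of the form \eqref{sde} with $V_0=0$, and it satisfies \eqref{moments}. Here $\sigma_\pm=1/2$. Put $\Sigma=\int_0^1\phi(\beta_t)^2dt$.

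\begin{proposition}\label{compute}
Suppose that $-s^{-1}\log\PP(\Sigma\ge s)\to q_*(q_*+1)/2$ as $s\to\infty$, where $q_*\in[0,\infty]$. Then $\gamma_2=q_*/4$ if $q_*<2$, and $\gamma_2\ge1/2$ otherwise.
\end{proposition}

\begin{proof}
By Theorem \ref{malliavin}, it suffices to show that $\vartheta_2=\min(1,q_*/2)$. Put $\rho=\cos\theta$. For $q\in(0,2)$ we use the function $f(u)=(\theta^2+|u|^2)^{q/2}$ on $\R^3$, whose Laplacian is
\[
\Delta f=q(\theta^2+|u|^2)^{q/2-2}\big(3\theta^2+(q+1)|u|^2\big).
\]

\emph{Lower bound on $\vartheta_2$.} Let $q<q_*$. Mark the solution for the rotated noise by a prime, and abbreviate $\phi=\phi(\beta_t)$, $\phi'=\phi(\beta'_t)$. Given $(\beta,\beta')$, the difference $u=\psi-\psi'$ is a martingale. Its components are orthogonal, and each has quadratic variation with density
\[
\sum_k(\phi^2+\phi'^2-2\rho\phi\phi'\cos u_k)\le\theta^2H_\theta+|\phi\phi'|\,|u|^2 .
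\]
Here $H_\theta=3\theta^{-2}\sup_t(\phi^2+\phi'^2-2\rho\phi\phi')$ has all moments bounded uniformly in $\theta$. So the drift of $f(u)$ is at most
\[
\tfrac12q(q+1)|\phi\phi'|f(u)+C\theta^q(H_\theta+|\phi\phi'|).
\]
Apply Gronwall's lemma conditionally on $(\beta,\beta')$. We have $\int|\phi\phi'|\le(\Sigma+\Sigma')/2$, and $\E e^{c\Sigma}<\infty$ for some $c>q(q+1)/2$. H\"older's inequality therefore gives $\E f(u_1)=O(\theta^q)$. Hence $\omega_2(\theta)^2\le C\theta^2+C\E(|u_1|^2\wedge1)=O(\theta^q)$.

\emph{Upper bound on $\vartheta_2$.} Let $q_*<q<2$. Keep $\beta$ fixed and rotate only the other Brownian motions. By the chaos expansion in the two groups of noises, this does not increase the $L^2$-distance in \eqref{chaos}. Now $u_1$ has the law of $U_\Sigma$, where $U$ is independent of $\Sigma$, starts at zero, and has generator $\frac12\sa\Delta$ with
\[
\sa(u)=2\sum_k(1-\rho\cos u_k).
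\]
It follows that $\omega_2(\theta)^2\ge\E\,\sa(U_\Sigma)-3\theta^2$.

Choose $c$ strictly between $q_*(q_*+1)/2$ and $q(q+1)/2$. Choose $r_0\in(0,1/2)$ with $(1-2r_0^2)q(q+1)/2\ge c$. For small $\theta$ and $|u|\le r_0$ we have $\sa\ge(1-2r_0^2)(\theta^2+|u|^2)$, and so $\frac12\sa\Delta f\ge cf$. Let $t_*$ be the first time at which $|U|=r_0$. Optional stopping gives $\E e^{-ct_*}\ge\theta^q$. By the tail assumption, $\PP(t_*\le\Sigma)\ge c'\theta^q$ for some $c'>0$.

It remains to see that $\sa(U)$ stays large after $t_*$. From $\Delta\sa=6-\sa$, $|\nabla\sa|^2\le4\sa$ and $\sa\le12$ we get
\[
\tfrac12\sa\,\Delta(\sa^{-1/4})\le\tfrac18\sa^{-1/4}(\sa-1)\le1-\tfrac18\sa^{-1/4}.
\]
Thus, for a diffusion started from $|u|=r_0$, we have $\E_u\sa(U_s)^{-1/4}\le\sa(u)^{-1/4}+8$ for all $s$. By Jensen's inequality, $\E_u\sa(U_s)$ is bounded below uniformly in $s$ and $\theta$. The strong Markov property gives $\E\,\sa(U_\Sigma)\ge c''\theta^q$ with $c''>0$, and hence $\vartheta_2\le q/2$.
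\end{proof}

\begin{theorem}\label{examples}
\begin{enumerate}
\item[(i)] For $l=1$ and $\phi(y)=by$ with $b>\pi/\sqrt{24}$, the system \eqref{torus} is an SDE in $\R^7$ with cubic Stratonovich coefficients, and $\gamma_2=\frac18(\sqrt{1+\pi^2/b^2}-1)$.
\item[(ii)] From a polynomial $P$ with integer coefficients one can compute an equation \eqref{sde}, with coefficients in $\mathbb Z[\pi]$ and $x_0\in\{0,1\}^d$, which satisfies \eqref{moments} and has the following property. If $P$ has an integer zero, then $\gamma_2=0$. Otherwise $\gamma_2\ge1/2$. Consequently, no algorithm decides whether such an equation admits a polynomial strong rate.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The Karhunen--Lo\`eve expansion gives $\Sigma=b^2\sum_{k\ge1}(\pi(k-\frac12))^{-2}\xi_k^2$, with independent standard Gaussians $\xi_k$. So the limit in Proposition \ref{compute} is $\pi^2/(8b^2)$. Solve for $q_*$.

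(ii) Compute a polynomial $P^*$ with integer coefficients such that $P^*(z)\ge|\nabla P(z')|$ whenever $|z-z'|_\infty\le1$. Put
\[
Q(z)=P(z)^2+P^*(z)^2\sum_i\sin^2(\pi z_i),\qquad\phi(y,z)=y^2e^{-y^2Q(z)}.
\]
As generators of the algebra take $y$, $z_i$, $\sin\pi z_i$, $\cos\pi z_i$ and $e^{-y^2Q}$.

Suppose that $P$ has no integer zero. If $z'$ is an integer point nearest to $z$, then
\[
1\le|P(z')|\le|P(z)|+P^*(z)|z-z'|\le\sqrt{2Q(z)} .
\]
So $\phi$ is bounded, and $q_*=\infty$.

Suppose that $z^*$ is an integer zero. Then $Q(z)\le C|z-z^*|^2$ near $z^*$. Write $\beta=(y,z)$. For large $s$, consider the event that $y_t\in[s,2s]$ and $|z_t-z^*|\le1/s$ for all $t\in[1/2,1]$. By the Gaussian tail and small ball estimates, it has probability at least $e^{-Cs^2}$. On it, $\Sigma\ge cs^4$. Hence $q_*=0$.

The last claim follows from the undecidability of Hilbert's tenth problem \cite{Mat70}.
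\end{proof}

\section{Comments and comparisons with existing literature}\label{sec:comments}

\subsection{Upper and lower error bounds (Section \ref{sec:appl})}
For regular, globally Lipschitz coefficients, optimal approximation is well understood \cite{CC80,MG04}. In that setting, Castell and Gaines \cite{CG96} proved the asymptotic efficiency of schemes based on ordinary differential equations. The limit law of the normalized Wong--Zakai error involves independent noises along brackets \cite{KP91}, and it is described by the linearization of \eqref{bracket} at $h=0$. Theorem \ref{main} shows that the nonlinear equation still governs the error when the linearization is not integrable.

The positive results of \cite{HJ20,HHJM24,DS22} rest on stability assumptions. They treat simpler schemes than \eqref{scheme}, and where they apply they can give the classical order without a loss $\varepsilon$. For recent work on the removal of large numerical trajectories, see \cite{Joh26}. Moment bounds on the derivative of the flow are not necessary for a rate. Indeed, appending $dy=(W^1_t)^4y\,dt$ with $y_0=0$ to an equation that contains $W^1$ as a coordinate destroys all such bounds, but does not change $\cE_p(n)$.

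The lower bounds in \cite{JMY16,Yar17} concern specially constructed equations. In the example of \cite{MY18}, the error is measured in the highest $L^p$-space that contains the solution. Sharp results for scalar equations with non-Lipschitz coefficients are in \cite{HH17,HHM19}. Like these works, we use that a method cannot distinguish paths which differ only between its evaluation times.

\subsection{Origin of the tools (Sections \ref{sec:AG} and \ref{sec:absorb})}
Our starting point was the pathwise view of the Alekseev--Gr\"obner formula in \cite{DFJS26}. The representation of $J^{-1}U^a(x)$ through the linear equation \eqref{Aeq} comes from the Malliavin calculus for finitely generated Lie modules of Kusuoka and Stroock \cite{KS87,Kus03}. The proof of (G3) starts from the usual zero--one law argument for H\"ormander's theorem. Steps 2 and 3 in Theorem \ref{absorb} follow Moser's homotopy method \cite{Mos65} and Cruzeiro's density formula \cite{Cru83}.

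Changing the noise to compensate for a perturbation is a familiar idea in ergodic theory \cite{HM06}. For numerical schemes, related couplings give estimates in law \cite{Dav14,FL15,HT24}. The additional step here is to hide the shift from an arbitrary adaptive method, at the sharp scales $h^{1/2}$ and $h$. This turns a coupling into a comparison of strong errors.

The modulus $\omega_p$ belongs to the decoupling approach to Besov spaces on Wiener space \cite{GY21}, and \eqref{hajlasz} is a pointwise inequality in the style of \cite{Haj96}. The system \eqref{torus} is modelled on isotropic stochastic flows \cite{BH86}. The function $Q$ is Richardson's device \cite{Ric68}.

\subsection{Scope}
The results apply, whenever \eqref{moments} holds, to Lotka--Volterra systems, polynomial oscillators, Lorenz systems and fixed Galerkin truncations of the Navier--Stokes equations, with arbitrary polynomial noise. They do not cover general smooth coefficients, the Heston model or infinite-dimensional equations. We do not decide whether the supremum $\gamma_p$ is itself attained. For average cost, Remark \ref{average} determines whether the optimal order is positive, but not its value.

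\appendix

\section{Proof of Lemma \ref{typical}}\label{app}

There are polynomially many blocks, windows and cells, and $R\ge n^\eta$. By Markov's inequality, it suffices in (G1), (G2) and (G4) to bound all moments of the normalized quantities on one block.

\emph{(G2).} Let $\lambda\in(l,l+1)$ with $l$ an integer. Then $\bar k=\Xi^{l+1}-\Xi^l$ and $\Xi^\lambda=\Xi^l+(\lambda-l)\bar k$. On each grid interval of length $2^{-l}$, the path $\bar k$ is a tent function times a centred Gaussian vector. These vectors are independent of each other and of $\Xi^l$, and $|\bar k|$ is of order $2^{-l/2}$.

The integral of $\bar k\otimes d\bar k$ over such an interval vanishes. So the increments of $\mathcal I=\int\bar k\otimes d\Xi^\lambda$ over these intervals are independent and centred, of order $2^{-l}$. Also, $\dot{\mathcal I}$ has bounded moments. Hence, for every $q$,
\[
\|\mathcal I_{s,t}\|_{L^q}\le C_q\min\big(2^{-l/2}|t-s|^{1/2},|t-s|\big)\le C_q2^{-(\frac12-3\eta)l}|t-s|^{\frac12+3\eta}.
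\]
The same bound holds for $\int\bar k\,dt$, with an additional factor $2^{-l/2}$. Apply Kolmogorov's criterion, and the Gaussian maximal inequality for $\|\bar k\|_\infty$. As $\mathcal I$ is affine in $\lambda$, only the two endpoints need to be considered. The remaining factor $2^{-\eta l}$ allows summation over $l$.

\emph{(G1).} We argue as in \cite[Section 3.3]{FH20}. Let $i\ne j$ and $l',l''\in\{l,l+1\}$. The iterated integral of $\Xi^{l',i}$ against $\Xi^{l'',j}$ is the conditional expectation of the Brownian iterated integral given these two interpolations. Its $2\alpha$-H\"older norm is thus at most the conditional expectation of the Brownian one. Doob's inequality bounds all moments of the supremum over $l$. The iterated integral at level $\lambda$ is a convex combination of these four integrals. The increments are treated in the same way, and they control the diagonal terms and the integrals involving time. This proves the first claim.

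By integration by parts and (G2), the $\lambda$-derivatives of both levels of the lift are uniformly $O(R^22^{-\lambda/3})$. The dyadic lifts converge almost surely to the Stratonovich lift. Integrate over $[\lambda,\infty)$ and interpolate with the $\alpha$-H\"older bound, where $\alpha>0.49$. This gives the second claim.

\emph{(G3).} First let $S$ run over $[0,1]$. By Blumenthal's law, the space
\[
\bigcap_{t>0}\operatorname{span}\{S_u:u\le t\}
\]
is almost surely deterministic. If $\varphi$ is orthogonal to it, then $\langle\varphi,S_t\rangle=0$ up to a positive stopping time. We have
\[
d\langle\varphi,Se_I\rangle=\sum_{\mu=0}^m\langle\varphi,Se_\mu e_I\rangle\circ dW^\mu .
\]
If the left-hand side vanishes up to that time, then so do the integrands with $\mu\ge1$, by quadratic variation, and hence also the one with $\mu=0$. By induction, $\langle\varphi,e_I\rangle=0$ for all $I$. So the path $S$ spans $\TT$ almost surely. Consequently, there is $c>0$ such that, with probability at least $1/2$, we have $\max_t|\langle\varphi,S_t\rangle|\ge c|\varphi|$ for all $\varphi$.

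Now divide a block into $R$ pieces of length $R^{-4}$. By scaling and independence, with probability at least $1-2^{-R}$, some piece $[u,v]$ satisfies
\[
\max_{t\in[u,v]}|\langle\varphi,S_u^{-1}S_t\rangle|\ge cR^{-2r}|\varphi|\quad\text{for all }\varphi .
\]
Under (G1), left multiplication by $S_u$ and its inverse are bounded. Since $K=2r+1$, the claim follows.

\emph{(G4).} The vectors $(\epsilon_j,\zeta_j)$ are independent, with a common law that does not depend on $h$ and has all moments. A window contains $\ell/h$ cells. Rosenthal's inequality gives the required bounds. \qed

\begin{thebibliography}{HHJM24}
\bibitem[BH86]{BH86} P. Baxendale and T. E. Harris. Isotropic stochastic flows. \emph{Ann. Probab.} 14 (1986).
\bibitem[CC80]{CC80} J. M. C. Clark and R. J. Cameron. The maximum rate of convergence of discrete approximations for stochastic differential equations. \emph{Lecture Notes in Control and Inform. Sci.} 25, Springer, 1980.
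\bibitem[CG96]{CG96} F. Castell and J. Gaines. The ordinary differential equation approach to asymptotically efficient schemes for solution of stochastic differential equations. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 32 (1996).
\bibitem[Cru83]{Cru83} A. B. Cruzeiro. \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires. \emph{J. Funct. Anal.} 54 (1983).
\bibitem[Dav14]{Dav14} A. M. Davie. KMT theory applied to approximations of SDE. In \emph{Stochastic Analysis and Applications 2014}, Springer, 2014.
\bibitem[DFJS26]{DFJS26} J. R. Dause, P. K. Friz, A. Jentzen and J. Song. Controlled fields, rough stochastic calculus, and It\^o--Wentzell--Alekseev--Gr\"obner identities. arXiv:2603.05388.
\bibitem[DS22]{DS22} P. Del Moral and S. S. Singh. Backward It\^o--Ventzell and stochastic interpolation formulae. \emph{Stochastic Process. Appl.} 154 (2022).
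\bibitem[FH20]{FH20} P. K. Friz and M. Hairer. \emph{A Course on Rough Paths}, 2nd ed. Springer, 2020.
\bibitem[FL15]{FL15} G. Flint and T. Lyons. Pathwise approximation of SDEs by coupling piecewise abelian rough paths. arXiv:1505.01298.
\bibitem[FV10]{FV10} P. K. Friz and N. B. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.
\bibitem[GY21]{GY21} S. Geiss and J. Ylinen. Decoupling on the Wiener space, related Besov spaces, and applications to BSDEs. \emph{Mem. Amer. Math. Soc.} 272 (2021).
\bibitem[Haj96]{Haj96} P. Haj\l asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996).
\bibitem[HH17]{HH17} M. Hefter and A. Herzwurm. Optimal strong approximation of the one-dimensional squared Bessel process. arXiv:1601.01455.
\bibitem[HHJ15]{HHJ15} M. Hairer, M. Hutzenthaler and A. Jentzen. Loss of regularity for Kolmogorov equations. \emph{Ann. Probab.} 43 (2015).
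\bibitem[HHJM24]{HHJM24} A. Hudde, M. Hutzenthaler, A. Jentzen and S. Mazzonetto. On the It\^o--Alekseev--Gr\"obner formula for stochastic differential equations. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60 (2024).
\bibitem[HHM19]{HHM19} M. Hefter, A. Herzwurm and T. M\"uller-Gronbach. Lower error bounds for strong approximation of scalar SDEs with non-Lipschitzian coefficients. arXiv:1710.08707.
\bibitem[HJ20]{HJ20} M. Hutzenthaler and A. Jentzen. On a perturbation theory and on strong convergence rates for stochastic ordinary and partial differential equations with nonglobally monotone coefficients. \emph{Ann. Probab.} 48 (2020).
\bibitem[HM06]{HM06} M. Hairer and J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
\bibitem[HT24]{HT24} Y. Hamaguchi and D. Taguchi. A generalized coupling approach for the weak approximation of stochastic functional differential equations. arXiv:2412.18523.
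\bibitem[JMY16]{JMY16} A. Jentzen, T. M\"uller-Gronbach and L. Yaroslavtseva. On stochastic differential equations with arbitrary slow convergence rates for strong approximation. \emph{Commun. Math. Sci.} 14 (2016).
\bibitem[Joh26]{Joh26} T. Johnston. Ignoring blow-ups for approximations. arXiv:2611.08208.
\bibitem[KP91]{KP91} T. G. Kurtz and P. Protter. Wong--Zakai corrections, random evolutions, and simulation schemes for SDEs. In \emph{Stochastic Analysis}, Academic Press, 1991.
\bibitem[KS87]{KS87} S. Kusuoka and D. Stroock. Applications of the Malliavin calculus, III. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34 (1987).
\bibitem[Kus03]{Kus03} S. Kusuoka. Malliavin calculus revisited. \emph{J. Math. Sci. Univ. Tokyo} 10 (2003).
\bibitem[Mat70]{Mat70} Yu. V. Matiyasevich. Enumerable sets are Diophantine. \emph{Soviet Math. Dokl.} 11 (1970).
\bibitem[MG04]{MG04} T. M\"uller-Gronbach. Optimal pointwise approximation of SDEs based on Brownian motion at discrete points. \emph{Ann. Appl. Probab.} 14 (2004).
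\bibitem[Mos65]{Mos65} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[MY18]{MY18} T. M\"uller-Gronbach and L. Yaroslavtseva. A note on strong approximation of SDEs with smooth coefficients that have at most linearly growing derivatives. arXiv:1707.08818.
\bibitem[Ric68]{Ric68} D. Richardson. Some undecidable problems involving elementary functions of a real variable. \emph{J. Symbolic Logic} 33 (1968).
\bibitem[WZ65]{WZ65} E. Wong and M. Zakai. On the convergence of ordinary integrals to stochastic integrals. \emph{Ann. Math. Statist.} 36 (1965).
\bibitem[Yar17]{Yar17} L. Yaroslavtseva. On non-polynomial lower error bounds for adaptive strong approximation of SDEs. \emph{J. Complexity} 42 (2017).
\end{thebibliography}

\end{document}
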